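\documentclass[10pt]{amsart}
\usepackage{amssymb, amsthm, amsmath}

\title[Integral points and primitive divisors on Drinfeld modules]{Uniform bounds for integral points and primitive divisors on Drinfeld modules}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\FF}{\mathbb{F}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\hh}{\hat{h}}
\newcommand{\Mcal}{\mathcal{M}}
\newcommand{\Ncal}{\mathcal{N}}
\newcommand{\Ecal}{\mathcal{E}}
\newcommand{\ord}{\operatorname{ord}}
\renewcommand{\epsilon}{\varepsilon}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\begin{abstract}
Let $\phi$ be a Drinfeld $\FF_q[T]$-module of rank $r$ over a finite extension $L$ of $\FF_q(T)$. We prove the analogue for $\phi$ of Lang's conjecture on integral points of elliptic curves: on a minimal model, a submodule of rank $\rho$ has at most $C^{1+\rho+\#S}$ points which are $S$-integral with respect to a given point of $L$, where $C$ depends only on $L$ and $r$. For fixed $\rho$ we also obtain a bound polynomial in $\#S$.

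We then prove a uniform Zsigmondy theorem. If $x\in L$ is not torsion, then $\phi_a(x)$ has a primitive divisor as soon as $\deg(a)$ exceeds a constant depending only on $L$ and $r$. If $L/\FF_q(T)$ is separable, this divisor may be taken to have multiplicity one.
\end{abstract}

\maketitle

\section{Introduction}
\label{sec:intro}

By a theorem of Siegel, an elliptic curve over a number field $F$ has finitely many $S$-integral points. Lang~\cite{lang} conjectured that on a quasi-minimal model their number is at most $C^{1+\rho+\#S}$, where $\rho$ is the Mordell-Weil rank and $C$ depends on $F$ alone. Silverman~\cite{silvsiegel} proved this for curves with integral $j$-invariant. Hindry and Silverman~\cite{hs} deduced it in general from Szpiro's Conjecture, and proved it over function fields of characteristic zero. There is a companion problem for the multiples of a non-torsion point $P$. For large $n$ there is a prime modulo which $P$ has order exactly $n$~\cite{silvwief}, and one asks whether ``large'' can be made independent of the curve and the point, as it can for Lucas sequences~\cite{bhv}.

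Now let $A=\FF_q[T]$ and $K=\FF_q(T)$, let $L/K$ be a finite extension, and let $\phi$ be a Drinfeld $A$-module over $L$. Both finiteness theorems have counterparts here. Ghioca and Tucker~\cite{gtequi} conjectured that a finitely generated submodule of $\phi(L)$ has finitely many points which are $S$-integral with respect to a given point. They proved this in~\cite{gtsiegel} under additional hypotheses, and the proof was completed by Coccia and Ghioca~\cite{cg}. Primitive divisor theorems are due to Hsia~\cite{hsia} and Ghioca and Tucker~\cite{gtequi}, and, for the sequence $\phi_{T^n}(x)$, to Zhao and Ji~\cite{zhaoji}. These results concern one Drinfeld module at a time. Alvarado~\cite{alvarado} has given explicit Zsigmondy bounds for certain modules of rank $2$ over $K$, but they grow with the degrees of the coefficients and with the number of bad places.

In this paper we prove both uniform statements, in every rank and over every $L$.

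As for elliptic curves, some minimality convention is needed, since a change of variables can remove all finite zeros from any finite set of non-zero points. For $u\in L^*$ write $\phi^u_a(X)=u^{-1}\phi_a(uX)$. At a finite place $v$, choose $u_v\in L^*$ of least valuation such that $\phi^{u_v}$ has $v$-integral coefficients, and put
\[v_\phi(y)=v(y/u_v).\]
This is the valuation of $y$ on a model minimal at $v$, and it is unchanged by $L$-isomorphism of the pair $(\phi, y)$. We say that $\phi$ has good reduction at $v$ if the leading coefficient of $\phi^{u_v}_T$ is a unit.

Let $S$ be a finite set of places containing the infinite ones. We call $\gamma\in L$ \emph{$S$-integral with respect to} $\alpha\in L$ if $v_\phi(\gamma-\alpha)\leq 0$ for all $v\notin S$. If $\phi$ is minimal outside $S$, then every point which is $S$-integral in the sense of~\cite{gtsiegel} has this property.

\begin{theorem}\label{th:integral}
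There is a constant $C$, depending only on $L/K$ and $r$, with the following property. Let $\phi/L$ be a Drinfeld module of rank $r$, let $\Gamma\subseteq\phi(L)$ be a submodule of finite rank $\rho$, let $\alpha\in L$, and let $S$ be a set of $s$ places containing the infinite ones. Then the number of $\gamma\in\Gamma$ which are $S$-integral with respect to $\alpha$ is at most
\[\min\left\{C^{1+\rho+s},\ C^{1+\rho}s^{1+\rho/r}\right\}.\]
\end{theorem}

The first bound has the form predicted by Lang, and the second is much smaller when $s$ is large compared to $\rho$.

For $x\in L$ and monic $a\in A$, a \emph{primitive divisor} of $\phi_a(x)$ is a finite place $v$ of good reduction such that $v_\phi(\phi_b(x))>0$ holds precisely when $a\mid b$. Its \emph{multiplicity} is $v_\phi(\phi_a(x))$. Write $\hh$ for the canonical height, $Q$ for the inseparable degree of $L/K$, and
\[|a|=q^{\deg(a)},\qquad \nu(a)=|a|^r\prod_{P\mid a}\left(1-|P|^{-r}\right),\]
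where $P$ runs over monic irreducible polynomials.

\begin{theorem}\label{th:zsig}
There are constants $N$, $C$ and $\theta>0$, depending only on $L/K$ and $r$, such that the following holds for every Drinfeld module $\phi/L$ of rank $r$, every non-torsion $x\in L$, and every monic $a\in A$. If $\mathcal{P}$ is the set of primitive divisors of $\phi_a(x)$ of multiplicity at most $Q$, then
\[\Big|\sum_{v\in\mathcal{P}}v_\phi(\phi_a(x))\deg(v)-\nu(a)\hh(x)\Big|\leq C|a|^{r-\theta}\hh(x).\]
In particular, $\mathcal{P}$ is non-empty whenever $\deg(a)\geq N$.
\end{theorem}

Thus, for separable $L/K$, every term of index beyond a uniform bound has a primitive divisor of multiplicity one. In general $Q$ cannot be lowered, since $\phi$ and $x$ might be defined over $K$.

The earlier work on Siegel's Theorem uses linear forms in Drinfeld logarithms, with constants depending on $\phi$ and on generators of $\Gamma$. We use instead an inequality for multiple zeros. Let $H(\phi)$ be the sum of the heights of the coefficients of $\phi_T$, and for $y\in L^*$ let
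\[E(y)=\sum_v\max\{0, v(y)-Q\}\deg(v).\]

\begin{theorem}\label{th:zeros}
There is a constant $C$, depending only on $L/K$ and $r$, such that if $\phi/L$ has rank $r$, if $k\geq 1$, and if $y\in L^*$ and $\beta\in L$ satisfy $y-\beta\in\phi_{T^k}(L)$, then
\[E(y)\leq Cq^{-k/2}\hh(y)+C^k\big(H(\phi)+\hh(\beta)\big).\]
\end{theorem}

To absorb the term $H(\phi)$, we need a lower bound for the canonical height.

\begin{theorem}\label{th:height}
There is a constant $C$, depending only on $L/K$ and $r$, such that every Drinfeld module of rank $r$ over $L$ has at most $C$ torsion points in $L$, and is $L$-isomorphic to a module $\phi$ satisfying
\begin{equation}\label{eq:reduced}H(\phi)\leq C\hh(x)\quad\text{for all non-torsion }x\in \phi(L).\end{equation}
\end{theorem}

The two assertions here correspond to conjectures of Poonen~\cite{poonenunif} and Ingram~\cite{ingramheight}. The proof combines several known ideas. Ingram~\cite{ingramjulia}, building on work of Ghioca~\cite{ghioca} and on~\cite{hs}, bounded the torsion when a large enough share of the height of $\phi$ comes from places with small component module, and our Lemma~\ref{lem:component} is a version of his bound for that module. With an averaging estimate of Baker~\cite{baker}, any positive share suffices. We obtain such a share by applying the $abc$ inequality to differences of small points, in the manner of Looper~\cite{looper}. For abelian varieties over function fields of characteristic zero, the corresponding theorem is due to Looper and Yap~\cite{looperyap}. The use of derivatives as a substitute for Roth's Theorem in characteristic $p$, which underlies Theorem~\ref{th:zeros}, goes back to Osgood~\cite{osgood} and Voloch~\cite{voloch}.

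Section~\ref{sec:prelims} fixes notation. Section~\ref{sec:local} contains two local estimates, from which we deduce Theorem~\ref{th:height} in Section~\ref{sec:global}. Section~\ref{sec:zeros}, which is independent of these two, proves Theorem~\ref{th:zeros}. We prove Theorem~\ref{th:integral} in Section~\ref{sec:integral}, and Theorem~\ref{th:zsig} in Section~\ref{sec:primitive}.

\section{Notation and preliminaries}
\label{sec:prelims}

The extension $L/K$ and the rank $r$ are fixed. We write $p$ for the characteristic and put $d=q^r$. Constants, including those implied by $O$ and $\ll$, depend only on $L/K$ and $r$. Logarithms are to the base $q$.

\subsection{Places and derivatives}
Each place $v$ of $L$ is normalized so that $v(L^*)=\ZZ$, and $\deg(v)$ is the degree of its residue field over $\FF_q$. For a finite set $S$ of places, $\deg(S)=\sum_{v\in S}\deg(v)$. With $\log|y|_v=-v(y)\deg(v)$ the product formula holds, and we set
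\[h(y)=\sum_v\log^+|y|_v,\qquad m_v(y)=\max\{0, v(y)\}\deg(v).\]
Then $\sum_v m_v(y)=h(y)$ for $y\neq 0$, and $L$ has finitely many elements of bounded height. Since $L$ is a function field in one variable over a perfect field, we have $T\in L^Q$ and $T\notin L^{pQ}$.

If $y\in L\setminus L^{pQ}$, and $Z$ is the set of places at which $y$ takes one of the values $0$, $1$, $\infty$, then
\begin{equation}\label{eq:abc}h(y)\ll \deg(Z)+1.\end{equation}
This is Mason's inequality~\cite{mason}, applied to the element $w\notin L^p$ with $y=w^{p^i}$, where $p^i\leq Q$.

Fix $z\in L\setminus L^p$ and write $y'=dy/dz$, so that $y'=0$ if and only if $y\in L^p$. With $\kappa_v=\max\{0, v(dz)\}$, which vanishes for almost all $v$, we have
\begin{equation}\label{eq:deriv}v(y')\geq v(y)-1-\kappa_v.\end{equation}
Also $v(y')\geq-\kappa_v$ whenever $v(y)\geq 0$, and so $h(y')\leq 2h(y)+O(1)$.

\subsection{Drinfeld modules and their heights}
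A Drinfeld module of rank $r$ over $L$ is an $\FF_q$-algebra homomorphism $a\mapsto\phi_a$, from $A$ to the ring of $\FF_q$-linear polynomials under composition, with
\[\phi_T(X)=a_0X+a_1X^q+\cdots+a_rX^{q^r},\qquad a_0=T,\quad a_r\neq 0.\]
We have $H(\phi)=\sum_{i=0}^rh(a_i)\geq 1$. For each place $v$, put
\[c_v=-\frac{\log|a_r|_v}{d-1},\qquad \|y\|_v=q^{-c_v}|y|_v,\qquad j_v=\max_{0\leq i\leq r}\left\{\log|a_i|_v+(q^i-1)c_v\right\}.\]
So $\|y\|_v$ is the size of $y$, and $q^{j_v}\geq 1$ the size of the largest coefficient, in a coordinate over $\overline{L}_v$ which makes $\phi_T$ monic. These quantities do not change when $(\phi, y)$ is replaced by $(\phi^u, y/u)$, and the $\|\cdot\|_v$ satisfy the product formula. Let
\[J=\sum_vj_v,\qquad B=\{v:j_v>0\}.\]
Then $1\leq J\ll H(\phi)$, and $j_v\geq\deg(v)/(d-1)$ for $v\in B$.

We always have $\log^+\|\phi_T(y)\|_v\leq d\log^+\|y\|_v+j_v$, and we have $\|\phi_T(y)\|_v=\|y\|_v^d$ once $\log\|y\|_v>j_v$. Hence $\log^+\|\phi_T(y)\|_v$ and $d\log^+\|y\|_v$ differ by at most $dj_v$. By telescoping, the limit $G_v(y)=\lim_n d^{-n}\log^+\|\phi_{T^n}(y)\|_v$ exists, and
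\begin{equation}\label{eq:green}\big|G_v(y)-\log^+\|y\|_v\big|\leq 2j_v.\end{equation}
It satisfies $G_v(y_1+y_2)\leq\max\{G_v(y_1), G_v(y_2)\}$ and $G_v(\phi_a(y))=|a|^rG_v(y)$. The canonical height of Denis~\cite{denis} is $\hh=\sum_vG_v$ (see~\cite{poonen}). It is subadditive, and
\[\hh(\phi_a(y))=|a|^r\hh(y),\qquad \hh(y)=h(y)+O(H(\phi)).\]
In particular it vanishes exactly on torsion points. Finally, the coefficients of $\phi^u_T$ are $a_iu^{q^i-1}$, and $\log|a_iu^{q^i-1}|_v\leq j_v+(q^i-1)\log\|u\|_v$. So~\eqref{eq:green} gives
\begin{equation}\label{eq:model}H(\phi^u)\ll J+\hh(u).\end{equation}

For $x\in L$ and $n\geq 1$ we write
\[V_n(x)=\{\phi_a(x):\deg(a)<n\},\]
an $\FF_q$-vector space, and we call $x$ \emph{$n$-free} if this space has dimension $n$.

\section{Two local estimates}
\label{sec:local}

In this section we fix a place $v$, and omit it from the notation for absolute values. The first lemma is the estimate of~\cite{baker}, specialized to a subgroup and with the dependence on $\phi$ made explicit. Put $\epsilon_n=4nd/(q^n-1)$, which tends to $0$ as $n\to\infty$.

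\begin{lemma}\label{lem:average}
If $x$ is $n$-free, then
\[\frac{1}{q^n-1}\sum_{0\neq y\in V_n(x)}\log\|y\|\leq d^nG_v(x)+\epsilon_nj_v.\]
\end{lemma}

\begin{proof}
After a change of coordinate over $\overline{L}_v$, we may suppose that $\phi_T$ is monic and $\|\cdot\|=|\cdot|$. Let $N=q^n$. Write each $0\leq i<N$ as $\sum_{k<n}e_kd^k$ with $0\leq e_k<d$, and let $P_i(X)=\prod_k\phi_{T^k}(X)^{e_k}$, which is monic of degree $i$. For $y\in V_n(x)$, inequality~\eqref{eq:green} gives
\[\log|P_i(y)|\leq\sum_ke_k\big(d^kG_v(y)+2j_v\big)\leq id^nG_v(x)+2ndj_v.\]
The determinant of the $N\times N$ matrix $(P_i(y))$ is the Vandermonde determinant of the group $V_n(x)$. Therefore
\[\frac{N}{2}\sum_{y\neq 0}\log|y|=\log|\det(P_i(y))|\leq\frac{N(N-1)}{2}d^nG_v(x)+2ndNj_v.\qedhere\]
\end{proof}

The second lemma is a form of the bound in~\cite[\S4]{ingramjulia} for the component module of the filled Julia set, which in turn rests on the method of~\cite{ghioca}. We need it for points which may lie slightly outside that set, so we give a proof.

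\begin{lemma}\label{lem:component}
For each integer $M\geq 1$ there is a non-zero $b\in A$, depending only on $M$, $q$ and $r$, with the following property. If $v$ is finite, $j_v\leq M\deg(v)$, and $x\in L$ satisfies $G_v(\phi_b(x))\leq\deg(v)$, then
\[\log\|\phi_{ab}(x)\|\leq-\frac{j_v}{d-1}\quad\text{for all }a\in A.\]
\end{lemma}

\begin{proof}
Let
\[D=\{y\in L:|a_iy^{q^i}|\leq|y|\text{ for }1\leq i\leq r\}=\{y\in L:\log\|y\|\leq-\sigma\},\]
where
\[\sigma=\max_{1\leq i\leq r}\frac{\log|a_i|+(q^i-1)c_v}{q^i-1}.\]
Since $|T|\leq 1$, the disk $D$ is a submodule, and $j_v/(d-1)\leq\sigma\leq j_v$. So it is enough to arrange that $\phi_b(x)\in D$. Define the \emph{level} of $y\in L$ by
\[\ell(y)=\max\left\{0, \left\lceil\frac{\log\|y\|+\sigma}{\deg(v)}\right\rceil\right\}.\]
It vanishes exactly on $D$, and outside $D$ it is a strictly increasing function of $|y|$. If $G_v(y)\leq\deg(v)$, then $\ell(y)\leq k$ by~\eqref{eq:green}, where $k=3M+1$.

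Let $m=rk(k+1)+1$, and let $b$ be the product of all monic polynomials of degree at most $m+k$. For a subspace $W$ of $\{a\in A:\deg(a)<m\}$, and $0\leq i\leq k$, put
\[\ell_i(W)=\max_{a\in W}\ell(\phi_{T^ia}(x)).\]
The hypothesis on $x$ gives $\ell_i(W)\leq k$.

Suppose that $\ell_0(W)>0$. The sequence $\ell_0(W), \dots, \ell_k(W)$ cannot be strictly increasing, so there is an $i<k$ with $\ell_i(W)>0$ and $\ell_{i+1}(W)\leq\ell_i(W)$. Choose $y_0$ of level $\ell_i(W)$ among the points $y=\phi_{T^ia}(x)$, $a\in W$. All of these points satisfy $|y|\leq|y_0|$ and $|\phi_T(y)|\leq|y_0|$. As $y_0\notin D$, the largest coefficient of $\phi_T(y_0X)$ has absolute value greater than $|y_0|$. Dividing by this coefficient and reducing, we get a non-zero polynomial of degree at most $q^r$ over the residue field which vanishes at the reduction of every $y/y_0$. Hence the $\FF_q$-linear map sending $a\in W$ to the reduction of $y/y_0$ has a kernel $W'$ of codimension at most $r$. We have $\ell_i(W')<\ell_i(W)$, and none of the other levels has increased.

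The sum $\sum_i\ell_i(W)$ is at most $k(k+1)$. Starting from the whole space, of dimension $m$, we therefore reach a non-zero $W$ with $\ell_0(W)=0$. Any non-zero $a$ in this $W$ divides $b$ and has $\phi_a(x)\in D$.
\end{proof}

\section{Points of small height}
\label{sec:global}

We first show that a point of small height forces an inequality of Szpiro type between $J$ and $\deg(B)$.

\begin{lemma}\label{lem:szpiro}
If $n\geq r+4$ and $x\in L$ is $n$-free, then
\[J\ll\deg(B)+1+d^n\hh(x)+\epsilon_nJ,\]
with an implied constant independent of $n$.
\end{lemma}

\begin{proof}
Let $V=V_n(x)$. For non-zero $y\in V$ put $\Delta(y)=\sum_{v\notin B}\big|\log\|y\|_v\big|$. Outside $B$ we have $G_v(y)=\log^+\|y\|_v$, so the product formula gives
\[\Delta(y)=2\sum_{v\notin B}G_v(y)+\sum_{v\in B}\log\|y\|_v.\]
By Lemma~\ref{lem:average}, the mean of $\Delta$ on $V\setminus\{0\}$ is at most $\eta=2d^n\hh(x)+\epsilon_nJ$. Call $y\in V$ \emph{typical} if $y\neq 0$ and $\Delta(y)\leq 32\eta$. Since $\#V\geq 32$, at most $1/16$ of the elements of $V$ are not typical. Replacing $(\phi, x)$ by $(\phi^u, x/u)$ for a typical $u$, we may assume that $1$ is a typical element of $V$.

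If $y_0, \dots, y_r\in V_{n-1}(x)$ are independent over $\FF_q$, then the Moore determinant $\det(y_k^{q^i})$ is non-zero, and the coefficients of $\phi_T$ form the unique solution of the linear system
\begin{equation}\label{eq:moore}\sum_{i=0}^ra_iy_k^{q^i}=\phi_T(y_k),\qquad 0\leq k\leq r.\end{equation}
We claim that $V\cap L^{pQ}$ has codimension at least $2$ in $V$. If not, the $y\in V_{n-1}(x)$ for which both $y$ and $\phi_T(y)$ lie in the field $L^{pQ}$ form a space of dimension at least $n-3\geq r+1$. Then~\eqref{eq:moore} gives $T=a_0\in L^{pQ}$, which is false.

Let $Y$ be the set of $y\in V\setminus L^{pQ}$ such that $y$ and $y-1$ are both typical. It contains at least $1-\frac14-\frac18>\frac12$ of the elements of $V$, so $Y+Y=V$. For $y\in Y$, the places outside $B$ at which $y$ is $0$, $1$ or $\infty$ have total degree at most
\[\Delta(y)+\Delta(y-1)+2\Delta(1)\leq 128\eta,\]
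because $|\cdot|_v=\|\cdot\|_v/\|1\|_v$. By~\eqref{eq:abc} we have $h(y)\ll\deg(B)+1+\eta$ on $Y$, and hence on all of $V$. Cramer's rule applied to~\eqref{eq:moore} gives the same bound for $H(\phi)$, and $J\ll H(\phi)$.
\end{proof}

\begin{proposition}\label{prop:small}
There is a constant $n_0$ such that $\hh(x)\geq J/n_0$ for every $\phi/L$ of rank $r$ and every $n_0$-free $x\in L$.
\end{proposition}

\begin{proof}
Otherwise there is a sequence of pairs $(\phi, x)$ along which $\hh(x)/J\to 0$, and such that for each $n$ the point $x$ is eventually $n$-free.

Suppose that $J$ is bounded on a subsequence. Normalize so that $x=1$. By~\eqref{eq:model}, $H(\phi)$ is bounded on this subsequence, so a single $\phi$ occurs infinitely often. For this $\phi$ the point $1$ is non-torsion of canonical height $0$, which is impossible. Thus $J\to\infty$.

Lemma~\ref{lem:szpiro}, with one large value of $n$, now gives a $c>0$ such that eventually $\deg(B)\geq cJ$. Fix an integer $M\geq 2/c$, and let $b$ be as in Lemma~\ref{lem:component}. The places with $j_v>M\deg(v)$ have total degree at most $cJ/2$. Those with $G_v(\phi_b(x))>\deg(v)$ have total degree at most $|b|^r\hh(x)=o(J)$, and the infinite places have bounded total degree. Removing all of these from $B$ leaves a set $B'$ with $\deg(B')\geq cJ/3$, eventually.

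Fix any $n$. Far enough along the sequence, $\phi_b(x)$ is $n$-free. For $y\in V_n(\phi_b(x))$ and $v\in B'$, Lemma~\ref{lem:component} gives $\log\|y\|_v\leq-\deg(v)/(d-1)^2$. We average the product formula over the non-zero $y$, using Lemma~\ref{lem:average} at the other places, and find that
\[0\leq-\frac{cJ}{3(d-1)^2}+d^n|b|^r\hh(x)+\epsilon_nJ.\]
Dividing by $J$ and passing to the limit, we get $\epsilon_n\geq c/(3(d-1)^2)$. This fails for large $n$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:height}]
By Proposition~\ref{prop:small}, each torsion point in $L$ is a root of $\phi_a$ for some non-zero $a$ of degree less than $n_0$. This bounds the torsion. Now choose a non-torsion $u\in L$ of least canonical height. By~\eqref{eq:model} and the proposition, $H(\phi^u)\ll\hh(u)$, and so $\phi^u$ satisfies~\eqref{eq:reduced}.
\end{proof}

\section{Multiple zeros}
\label{sec:zeros}

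A multiple zero of $y=\phi_{T^k}(\delta)+\beta$ is a common zero of $y$ and $y'$. We will find an additive combination of $y$ and $y'$ which is non-zero, and which has much smaller height than $y$.

Let $\Mcal$ be the $L$-vector space of $\FF_q$-linear polynomials in $X$, and let $\Ncal\supseteq\Mcal$ be the space of $\FF_q$-linear polynomials in $X$ and $Y$. Both are left modules over the twisted polynomial ring $L\{\tau\}$, with $\tau g=g^q$. The \emph{order} $\ord(g)$ of $g\in\Ncal$ is the logarithm of its degree, and the order of an element of $L\{\tau\}$ is its degree in $\tau$. Put $\xi(X)=\sum_{i=0}^ra_i'X^{q^i}$, and define an $L\{\tau\}$-linear operator $t$ on $\Ncal$ by
\[(tg)(X, Y)=g\big(\phi_T(X),\ TY+\xi(X)\big).\]
It preserves $\Mcal$, where it raises orders by exactly $r$. Since $\phi_T(\delta)'=T\delta'+\xi(\delta)$ for $\delta\in L$, the polynomials $f_0=t^kX$ and $f_1=t^kY$ satisfy
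\begin{equation}\label{eq:chain}f_0(\delta, \delta')=\phi_{T^k}(\delta),\qquad f_1(\delta, \delta')=\phi_{T^k}(\delta)'.\end{equation}

Write $n=rk$. Then $f_0\in\Mcal$ has order $n$, and $f_1-T^kY\in\Mcal$ has order at most $n$. It follows that the $t$-stable submodule
\[I=t^k\Ncal=L\{\tau\}f_0+L\{\tau\}f_1\]
is free with basis $f_0, f_1$, that $I\cap\Mcal=L\{\tau\}f_0$, and that $\dim_L(\Ncal/I)=n$.

Call $\phi$ \emph{degenerate} if $T'=0$ and there is a $\lambda\in L$ with $a_i'=\lambda a_i$ for $1\leq i\leq r$. This cannot happen when $Q=1$.

\begin{lemma}\label{lem:order}
If $\phi$ is not degenerate, then every non-zero $g\in I$ has order at least $(k-1)/2$.
\end{lemma}

\begin{proof}
Suppose that $g=P(X)+\sum_{i=0}^mR_iY^{q^i}$ has order $m<(k-1)/2$. In $L[t]$, let $\pi=\prod_{i=0}^m(t-T^{q^i})$ and $\pi_i=\pi/(t-T^{q^i})$. Since $(t-T^{q^i})Y^{q^i}=\xi^{q^i}$, we have
\begin{equation}\label{eq:eliminate}\pi g=\pi P+\sum_{i=0}^mR_i\pi_i\xi^{q^i}\in I\cap\Mcal.\end{equation}
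This element has order at most $m+r(m+1)\leq r(2m+1)<n$, so it vanishes. As $\Mcal$ is torsion-free over $L[t]$, some $R_i$ is non-zero. Also $\pi_i(T^{q^i})\neq 0$, because $T$ is transcendental over $\FF_q$. Reducing the right side of~\eqref{eq:eliminate} modulo $(t-T^{q^i})\Mcal$, we conclude that
\[\xi^{q^i}=(t-T^{q^i})w\quad\text{for some }w\in\Mcal.\]
Comparison of orders gives $\ord(w)\leq i$. If the lowest term of $w$ were $w_lX^{q^l}$ with $l<i$, then the right side would contain the term $w_l(T^{q^l}-T^{q^i})X^{q^l}$, which the left side does not. So $w=w_iX^{q^i}$ for some $w_i\in L$, and
\[\xi(X)^{q^i}=w_i\big(\phi_T(X)-TX\big)^{q^i}.\]
This says that $\phi$ is degenerate, with $\lambda=a_r'/a_r$.
\end{proof}

\begin{lemma}\label{lem:generators}
If $\phi$ is not degenerate, then $I$ is generated by two elements of order at most $n-(k-1)/2$.
\end{lemma}

\begin{proof}
As $I$ has finite codimension, it is not generated by one element. Choose generators $g_0, g_1$, of orders $m_0\leq m_1$, with $m_0+m_1$ minimal. The homogeneous parts of degree $q^{m_1}$ in $\tau^{m_1-m_0}g_0$ and $g_1$ are not proportional, or else we could lower the order of $g_1$. This remains true after applying powers of $\tau$, so for $U, W\in L\{\tau\}$ we have
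\[\ord(Ug_0+Wg_1)=\max\{\ord(U)+m_0,\ \ord(W)+m_1\}.\]
For large $N$, the codimension of $I$ among polynomials of order at most $N$ is therefore
\[2(N+1)-(N+1-m_0)-(N+1-m_1)=m_0+m_1.\]
Hence $m_1=n-m_0$, and Lemma~\ref{lem:order} finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:zeros}]
Write $y=\phi_{T^k}(\delta)+\beta$ and $H=H(\phi)$. Since $d^k\hh(\delta)\leq\hh(y)+\hh(\beta)$ and $h=\hh+O(H)$, it suffices to prove that
\begin{equation}\label{eq:goal}E(y)\ll q^{-k/2}d^kh(\delta)+C^k\big(H+h(\beta)\big)\end{equation}
for some constant $C$.

\medskip
\noindent\textbf{Case 1:} $\phi$ is not degenerate.

Let $\Ecal$ be the $L$-vector space of pairs $(U, W)$ of elements of $L\{\tau\}$, of order at most $n$, such that
\[\ord(Uf_0+Wf_1)\leq n-(k-1)/2.\]
Both generators in Lemma~\ref{lem:generators} come from pairs in $\Ecal$. Indeed, if $Uf_0+Wf_1$ has order at most $n$, then its terms in $Y$ show that $\ord(W)\leq n$, and then $\ord(U)+n\leq 2n$. Since $f_0, f_1$ is a basis of $I$, the pair $(1, 0)$ is a left $L\{\tau\}$-combination of these two pairs. As $y\neq 0$, the $L$-linear form
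\[(U, W)\mapsto U(y)+W(y')\]
does not vanish identically on $\Ecal$.

Let $e_v=\max_i\max\{\log^+|a_i|_v, \log^+|a_i'|_v\}$, so that $\sum_ve_v\ll H$. By induction on $k$, each coefficient $c$ of $f_0$ or $f_1$ satisfies
\[\log|c|_v\leq(1+d+\cdots+d^{k-1})e_v\leq d^ke_v.\]
The space $\Ecal$ is cut out by linear equations in $2n+2$ unknowns, whose coefficients are of the form $c^{q^i}$ with $i\leq n$. By Cramer's rule, it has a basis whose non-zero entries are, up to sign, minors of this system. Put $b_v=(2n+3)d^{2k}e_v$. Then some basis vector $(U, W)$ has
\[w=U(y)+W(y')\neq 0,\]
and at every $v$ the coefficients of $U$, $W$ and $g=Uf_0+Wf_1$ have absolute value at most $q^{b_v}$.

By~\eqref{eq:chain} we have $w=g(\delta, \delta')+U(\beta)+W(\beta')$, and so
\[h(w)\leq\sum_vb_v+q^{n-(k-1)/2}\big(h(\delta)+h(\delta')\big)+q^n\big(h(\beta)+h(\beta')\big).\]
On the other hand, if $v(y)>1+\kappa_v$, then~\eqref{eq:deriv} gives
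\[m_v(w)\geq(v(y)-1-\kappa_v)\deg(v)-b_v.\]
Summing, we obtain $E(y)\leq h(w)+\sum_vb_v+O(1)$, and~\eqref{eq:goal} follows.

\medskip
\noindent\textbf{Case 2:} $\phi$ is degenerate.

Here $Q>1$. By induction on $Q$, we may assume~\eqref{eq:goal} with $T^{1/p}\in L$ in the role of $T$, and with $Q/p$ in the role of $Q$.

Replace $\phi$ by $\phi^{a_r}$, and divide $y$, $\delta$ and $\beta$ by $a_r$. This alters $E(y)$, $h(\delta)$, $h(\beta)$ and $H$ by $O(H)$, which is harmless. For $i\geq 1$, the new coefficient $a_ia_r^{q^i-1}$ has derivative $q^i\lambda a_ia_r^{q^i-1}=0$. So we may assume that all coefficients of $\phi_T$ lie in $L^p$, and then $y'=T^k\delta'+\beta'$.

If $y'\neq 0$, then~\eqref{eq:deriv} gives $E(y)\leq h(y')+O(1)\ll h(\delta)+h(\beta)+k$, which is enough. If $y'=0$, then $y$ lies in $L^p$, and so do
\[\delta_1=\delta+T^{-k}\beta\quad\text{and}\quad\beta_1=y-\phi_{T^k}(\delta_1)=\beta-\phi_{T^k}(T^{-k}\beta).\]
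We have $h(\delta_1)\leq h(\delta)+h(\beta)+O(k)$ and $h(\beta_1)\ll d^k(H+h(\beta)+k)$. Now take $p$th roots in the equation $y=\phi_{T^k}(\delta_1)+\beta_1$, including in the coefficients of $\phi_T$. Since
\[E(y)=p\sum_v\max\{0, v(y^{1/p})-Q/p\}\deg(v),\]
the induction hypothesis gives~\eqref{eq:goal}, with a larger $C$.
\end{proof}

\section{Integral points}
\label{sec:integral}

As in~\cite{silvsiegel}, we count by combining a gap principle with a packing estimate.

\begin{lemma}\label{lem:packing}
Let $\Gamma\subseteq\phi(L)$ be finitely generated of rank $\rho$, and let $0<R_1\leq R_2$. If $Z$ is a finite subset of a coset of $\Gamma$, and $R_1\leq\hh(y_1-y_2)\leq R_2$ for all distinct $y_1, y_2\in Z$, then
\[\#Z\leq q^\rho(4R_2/R_1)^{\rho/r}.\]
\end{lemma}

\begin{proof}
The function $\hh$ descends to $\Gamma/\Gamma^{\mathrm{Tors}}\cong A^\rho$, and extends by homogeneity to $K^\rho$. If $e_i$ is the standard basis, subadditivity gives
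\[|\hh(y)-\hh(z)|\leq\sum_i|y_i-z_i|^r\hh(e_i).\]
So $\hh$ extends continuously to $K_\infty^\rho$, where $K_\infty=\FF_q((1/T))$. The extension is subadditive and homogeneous of degree $r$. Its zeros form a subspace, and it descends to the quotient by this subspace, of dimension $\rho'\leq\rho$. There the sets $\mathcal{B}(R)=\{\hh\leq R\}$, for $R>0$, are compact neighbourhoods of $0$. Moreover $\mathcal{B}(dR)=T\mathcal{B}(R)$ has $q^{\rho'}$ times the Haar measure of $\mathcal{B}(R)$.

Fix $y_0\in Z$. The translates of $\mathcal{B}(R_1/3)$ by the points $y-y_0$, for $y\in Z$, are disjoint and lie in $\mathcal{B}(4R_2/3)$. Hence $\#Z\leq q^{m\rho'}$, where $m$ is the least integer with $q^{rm}\geq 4R_2/R_1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:integral}]
The statement is invariant under $L$-isomorphism, so we may assume~\eqref{eq:reduced}. Write $H=H(\phi)$. It suffices to bound the size of any finite set $Y$ of differences $y=\gamma-\alpha$, where $\gamma\in\Gamma$ is $S$-integral with respect to $\alpha$. We may therefore take $\Gamma$ to be finitely generated. We write $C$ for a constant which may grow from line to line.

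Fix $k$ so that the coefficient of $\hh(y)$ in Theorem~\ref{th:zeros} is at most $1/2$. The torsion of $\Gamma$ has bounded order, so $\Gamma/\phi_{T^k}(\Gamma)$ has $O(q^{k\rho})$ elements. At the cost of a factor $C^{1+\rho}$, we may assume that the difference of any two distinct elements of $Y$ lies in $\phi_{T^k}(\Gamma)$ and is not torsion. For such a pair,~\eqref{eq:reduced} gives the gap principle
\begin{equation}\label{eq:gap}\sum_{v\in S}\min\{m_v(y_1), m_v(y_2)\}\leq h(y_1-y_2)\ll\hh(y_1-y_2).\end{equation}

If $y\in Y$ and $v\notin S$, then $v(y)\leq v(u_v)\leq\sum_i\max\{0, -v(a_i)\}$. Thus $\sum_{v\notin S}m_v(y)\leq H$, and $\sum_{v\in S}m_v(y)=\hh(y)+O(H)$. So there is a constant $C_0$ such that
\begin{equation}\label{eq:mass}\tfrac34\hh(y)\leq\sum_{v\in S}m_v(y)\leq\tfrac32\hh(y)\end{equation}
whenever $\hh(y)>C_0H$. By~\eqref{eq:reduced} and Lemma~\ref{lem:packing}, at most $C^\rho$ elements of $Y$ have $\hh(y)\leq C_0H$. We discard these.

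Let $\beta$ be an element of least canonical height among those which remain, and put $S(y)=\{v\in S:v(y)>0\}$. By~\eqref{eq:mass} and Theorem~\ref{th:zeros},
\[\tfrac34\hh(y)\leq Q\deg(S(y))+E(y)\leq Q\deg(S(y))+\tfrac12\hh(y)+O(\hh(\beta)).\]
Together with~\eqref{eq:mass} and the choice of $\beta$, this gives
\begin{equation}\label{eq:range}\hh(y)\ll\deg(S(y))+\hh(\beta)\ll\hh(y)\quad\text{for all }y\in Y.\end{equation}

There are at most $2^s$ possibilities for $S(y)$. So, by~\eqref{eq:range}, the numbers $\hh(y)$ are covered by $O(2^s)$ intervals of the form $[R, 2R]$. Within one interval, sort the points according to the vector of non-negative integers
\[\big(\lfloor 4s\,m_v(y)/R\rfloor\big)_{v\in S}.\]
Its entries sum to at most $12s$, by~\eqref{eq:mass}, so there are at most $2^{13s}$ classes. For distinct $y_1, y_2$ in one class, the left side of~\eqref{eq:gap} is at least $\frac34R-\frac14R$. Hence $R\ll\hh(y_1-y_2)\leq 4R$, and by Lemma~\ref{lem:packing} each class has at most $C^\rho$ elements. This proves the first bound.

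For the second, we attach to each $y\in Y$ a place $v\in S$ and a number $R>0$. If $\deg(S(y))\leq\hh(\beta)$, we choose $v$ to maximize $m_v(y)$, and take $R=\hh(\beta)/(2s)$. Otherwise we choose $v\in S(y)$ of largest degree, and take $R=\deg(v)$. In either case,~\eqref{eq:mass} and~\eqref{eq:range} show that
\[m_v(y)\geq R\quad\text{and}\quad\hh(y)\ll sR.\]
At most $2s$ pairs $(v, R)$ occur. Distinct points with the same pair satisfy $R\ll\hh(y_1-y_2)\ll sR$, by~\eqref{eq:gap}, and so each pair accounts for at most $C^\rho s^{\rho/r}$ points.
\end{proof}

\begin{remark}
Theorem~\ref{th:integral} extends to Drinfeld modules of generic characteristic over any coefficient ring $A'$, with $C$ depending also on $A'$. One restricts the action to a subring $\FF_q[T]$, which multiplies both $r$ and $\rho$ by the rank of $A'$ over $\FF_q[T]$.
\end{remark}

\section{Primitive divisors}
\label{sec:primitive}

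Here we let $k$ grow in Theorem~\ref{th:zeros}. This gives a power saving, which is enough to survive M\"{o}bius inversion. We will use the standard fact that $a$ has $O_\epsilon(|a|^\epsilon)$ monic divisors, for each $\epsilon>0$.

\begin{proof}[Proof of Theorem~\ref{th:zsig}]
Again we may assume~\eqref{eq:reduced}, so that $1\leq H(\phi)\ll\hh(x)$. Let $C\geq 1$ be as in Theorem~\ref{th:zeros}. Choose $0<\epsilon\leq 1$ with $(Cd)^\epsilon\leq q^{1/2}$, and put $\theta=\epsilon/4$ and $k=1+\lfloor\epsilon\deg(a)\rfloor$.

Let $b$ be a monic divisor of $a$, and let $b_0$ be its remainder modulo $T^k$. We apply Theorem~\ref{th:zeros} to $y=\phi_b(x)$ and $\beta=\phi_{b_0}(x)$. Since $\hh(\beta)\leq d^k\hh(x)$, we get
\begin{equation}\label{eq:saving}E(\phi_b(x))\ll\big(q^{-k/2}|a|^r+(Cd)^k\big)\hh(x)\ll|a|^{r-2\theta}\hh(x).\end{equation}

Let $\Sigma$ consist of the poles of $x, a_0, \dots, a_r$ and the zeros of $a_r$ and $a$. Then
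\[\deg(\Sigma)\ll(1+\deg(a))\hh(x)\ll|a|^{r-2\theta}\hh(x).\]
The places in $\Sigma$ contribute at most $Q\deg(\Sigma)+E(\phi_b(x))$ to the sum $\sum_vm_v(\phi_b(x))=h(\phi_b(x))$. Therefore
\begin{equation}\label{eq:outside}\sum_{v\notin\Sigma}m_v(\phi_b(x))=\big(|b|^r+O(|a|^{r-2\theta})\big)\hh(x).\end{equation}

At a place $v\notin\Sigma$, the module $\phi$ has good reduction and $v_\phi=v$. Let $o_v$ be the monic generator of the annihilator of $x$ modulo $v$. If $v(y)>0$ and $c\in A$ is a unit at $v$, then $v(\phi_c(y))=v(y)$, because the linear term dominates. All divisors of $a$ are units at $v$. So for $b\mid a$, the number $m_v(\phi_b(x))$ equals $m_v(\phi_a(x))$ if $o_v\mid b$, and is zero otherwise. With $\mu$ the M\"{o}bius function of $A$, it follows that
\[\sum_{b\mid a}\mu(a/b)m_v(\phi_b(x))=\begin{cases}m_v(\phi_a(x))&\text{if }o_v=a,\\ 0&\text{otherwise.}\end{cases}\]
Since $\sum_{b\mid a}\mu(a/b)|b|^r=\nu(a)$, summing over $v\notin\Sigma$ and using~\eqref{eq:outside} yields
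\[\sum_{v\notin\Sigma,\ o_v=a}m_v(\phi_a(x))=\big(\nu(a)+O(|a|^{r-\theta})\big)\hh(x).\]

The places in this sum are exactly the primitive divisors outside $\Sigma$. Those of multiplicity greater than $Q$ contribute at most $(Q+1)E(\phi_a(x))$, which is within the error term by~\eqref{eq:saving}. The places in $\mathcal{P}\cap\Sigma$ contribute at most $Q\deg(\Sigma)$ to the sum in the theorem. This proves the estimate. Finally, each factor $1-|P|^{-r}$ is at least $1/2$, so the bound on the number of divisors gives $\nu(a)\gg|a|^{r-\theta/2}$. The main term therefore exceeds the error once $\deg(a)$ is larger than a constant.
\end{proof}

\begin{thebibliography}{99}

\bibitem{alvarado} M.~Alvarado, Explicit Zsigmondy bounds for families of Drinfeld modules of rank 2, arXiv:2505.04213.

\bibitem{baker} M.~Baker, A lower bound for average values of dynamical Green's functions, \emph{Math. Res. Lett.} \textbf{13} (2006).

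\bibitem{bhv} Yu.~Bilu, G.~Hanrot, and P.~M.~Voutier, Existence of primitive divisors of Lucas and Lehmer numbers, \emph{J. Reine Angew. Math.} \textbf{539} (2001).

\bibitem{cg} S.~Coccia and D.~Ghioca, A variant of Siegel's theorem for Drinfeld modules, arXiv:2303.00118.

\bibitem{denis} L.~Denis, Hauteurs canoniques et modules de Drinfeld, \emph{Math. Ann.} \textbf{294} (1992).

\bibitem{ghioca} D.~Ghioca, The local Lehmer inequality for Drinfeld modules, \emph{J. Number Theory} \textbf{123} (2007).

\bibitem{gtequi} D.~Ghioca and T.~J.~Tucker, Equidistribution and integral points for Drinfeld modules, \emph{Trans. Amer. Math. Soc.} \textbf{360} (2008).

\bibitem{gtsiegel} D.~Ghioca and T.~J.~Tucker, Siegel's theorem for Drinfeld modules, \emph{Math. Ann.} \textbf{339} (2007).

\bibitem{hs} M.~Hindry and J.~H.~Silverman, The canonical height and integral points on elliptic curves, \emph{Invent. Math.} \textbf{93} (1988).

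\bibitem{hsia} L.-C.~Hsia, On the reduction of a non-torsion point of a Drinfeld module, \emph{J. Number Theory} \textbf{128} (2008).

\bibitem{ingramheight} P.~Ingram, A lower bound for the canonical height associated to a Drinfeld module, arXiv:1210.2340.

\bibitem{ingramjulia} P.~Ingram, The filled Julia set of a Drinfeld module and uniform bounds for torsion, arXiv:1210.3059.

\bibitem{lang} S.~Lang, \emph{Elliptic Curves: Diophantine Analysis}, Springer, 1978.

\bibitem{looper} N.~R.~Looper, Dynamical uniform boundedness and the $abc$-conjecture, \emph{Invent. Math.} \textbf{225} (2021).

\bibitem{looperyap} N.~R.~Looper and J.~W.~Yap, Uniform boundedness of small points on abelian varieties over function fields, arXiv:2603.23396.

\bibitem{mason} R.~C.~Mason, \emph{Diophantine Equations over Function Fields}, Cambridge University Press, 1984.

\bibitem{osgood} C.~F.~Osgood, Effective bounds on the ``Diophantine approximation'' of algebraic functions over fields of arbitrary characteristic and applications to differential equations, \emph{Indag. Math.} \textbf{37} (1975).

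\bibitem{poonen} B.~Poonen, Local height functions and the Mordell-Weil theorem for Drinfeld modules, \emph{Compositio Math.} \textbf{97} (1995).

\bibitem{poonenunif} B.~Poonen, Torsion in rank 1 Drinfeld modules and the uniform boundedness conjecture, \emph{Math. Ann.} \textbf{308} (1997).

\bibitem{silvsiegel} J.~H.~Silverman, A quantitative version of Siegel's theorem: integral points on elliptic curves and Catalan curves, \emph{J. Reine Angew. Math.} \textbf{378} (1987).

\bibitem{silvwief} J.~H.~Silverman, Wieferich's criterion and the $abc$-conjecture, \emph{J. Number Theory} \textbf{30} (1988).

\bibitem{voloch} J.~F.~Voloch, Explicit $p$-descent for elliptic curves in characteristic $p$, \emph{Compositio Math.} \textbf{74} (1990).

\bibitem{zhaoji} Z.~Zhao and Q.~Ji, Zsigmondy theorem for arithmetic dynamics induced by a Drinfeld module, \emph{Int. J. Number Theory} \textbf{15} (2019).

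\end{thebibliography}

\end{document}
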